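\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\vr}{\varrho}
\newcommand{\pd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfr}{\mathbf{r}}
\newcommand{\bfeta}{\boldsymbol{\eta}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\lec}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
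\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Asymptotic Stability in the Energy Space of the\\
$N$-Fermion Hartree Ground State at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the time-dependent Hartree (or reduced Hartree--Fock)
equation for $N$ fermions in a trapping potential. We perturb a ground
state in $H^1$, with no restriction on $N$ or on the strength of the
interaction. We prove that, for a generic short-range potential and a
generic short-range pair interaction, the solution splits as
$t\to\infty$ into a stationary state and a free wave. The stationary
state is not the ground state: some charge escapes, and the orbitals are
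left with fractional occupation numbers.

Mean-field equations of Hartree, Hartree--Fock and Kohn--Sham type are
the standard models for the dynamics of electrons in molecules. Their
Cauchy problem and their ground states are classical subjects, see e.g.\
\cite{BDF,So}. Much less is known about the way in which an excited
molecule relaxes. Pusateri and Sigal \cite{PS} list the stability of
static solutions among the basic problems for these equations, and point
to external potentials as a case left open by their scattering theory.
The results known for several orbitals fall into three groups.

1. Orbital stability of minimizers, by the variational method of
\cite{CL}; see \cite{DFL}. This gives no convergence.

2. Linear response. Dupuy, Letournel and Levitt \cite{DLL} study the
linearization at a non-degenerate Kohn--Sham ground state. They justify
it on finite time intervals, and show that embedded excitations become
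resonances when the interaction is weak.

3. Nonlinear scattering and asymptotic stability in the absence of bound
orbitals, either near the vacuum \cite{PS,KLYY} or near a homogeneous gas
\cite{LS,NY}.

We consider
\begin{equation}\label{H}
 i\pd_t u=(-\Delta+V+w*\rho_u)u,\qquad \rho_u=\sum_{j=1}^N|u_j|^2,
 \qquad u(0)=u_0\in H^1(\R^3)^N .
\end{equation}
Here $V$ belongs to the space $\cS$ of real Schwartz functions and $w$
to its even subspace $\cS_e$. We regard $u=(u_1,\dots,u_N)$ as a row.
Operators on $L^2$ act on each entry, and $N\times N$ matrices act from
the right. We write $u\cdot v=\sum u_jv_j$, and $u^*v$ for the matrix
with entries $(u_j,v_k)=\int\bar u_jv_k$. The orbitals are orthonormal:
$u_0^*u_0=1$. Equation \eqref{H} is globally well posed in $H^1$, is
invariant under $u\mapsto u\Theta$ for $\Theta\in U(N)$, and conserves
$u^*u$ and the energy
\[
 \cE(u)=\int |\nabla u|^2+V\rho_u+\tfrac12(w*\rho_u)\rho_u\,dx .
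\]

Let $\Phi=(\phi_1,\dots,\phi_N)$ be real and orthonormal, and put
\[
 H=-\Delta+U,\qquad U=V+w*\rho_\Phi .
\]
Suppose that $H\phi_j=e_j\phi_j$, where $e_1\le e_2\le\cdots$ are the
negative eigenvalues of $H$. If there are exactly $N$ of them, set
$e_{N+1}=0$. Let $\Lambda=\operatorname{diag}(e_1,\dots,e_N)$, let $P$ be
the orthogonal projection onto the span of $\phi_1,\dots,\phi_N$, let
$P^\perp=1-P$, and define
\[
 DQ=P^\perp(HQ-Q\Lambda),\qquad
 WQ=P^\perp\big[\big(w*(\Phi\cdot P^\perp Q)\big)\Phi\big].
\]
We call $\Phi$ a \emph{non-degenerate ground state} if
\begin{equation}\label{gs}
 e_N<e_{N+1},\qquad D+2W\ge c>0\ \text{ on }\Ran P^\perp .
\end{equation}
This says that the Hessian of $\cE$ is positive transversally to the
orbit $\Phi\,U(N)$. If $\widehat w\ge0$, the second condition follows
from the first, and $\Phi$ is the global minimizer, unique up to $U(N)$.
Every $U\in\cS$ with $e_N<e_{N+1}$ and every $w$ with $\widehat w\ge0$,
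however large, give an example, with $V=U-w*\rho_\Phi$. Non-degenerate
ground states persist under small changes of $(V,w)$, see
Subsection~\ref{ss:red}.

The linearized dynamics of $(Q,\bar Q)$, for $Q\in\Ran P^\perp$, is
generated by
\[
 \cL=\begin{pmatrix}D+W&W\\-W&-D-W\end{pmatrix}=\cL_0+B,\qquad
 \cL_0(X,Y)=(-\Delta X-X\Lambda,\ \Delta Y+Y\Lambda).
\]
Its essential spectrum is $\{\tau\in\R:|\tau|\ge m\}$, where $m=-e_N$.
Let $Z=\LR{x}^{-4}L^2$ and $Z'=\LR{x}^{4}L^2$, so that $B:Z'\to Z$ is
bounded. We write
\[
 R_0(\lambda)=(-\Delta-\lambda-i0)^{-1},\qquad
 \cR(\tau)=(\cL_0-\tau-i0)^{-1}.
\]
The wave emitted at frequency $\tau$ by a source $\bff=(f,f')\in Z$ is
measured by
\[
 \Gamma(\tau)\bff=\big(k_j^{1/2}\widehat f_j(k_j\,\cdot)\big)_{j=1}^N
 \in L^2(S^2)^N,\qquad k_j=\max(e_j+\tau,0)^{1/2}.
\]
We first prove asymptotic stability under three assumptions, and then
prove that they hold generically.

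\medskip
{\bf Assumption 1}: $1+B\cR(\tau)$ is invertible on $Z$ for all
$\tau\ge m$.

\medskip
Thus $\cL$ has no eigenvalues or resonances in its essential spectrum.
It then has finitely many eigenvalues $\nu_a\in(0,m)$. List them with
multiplicity, together with the differences $e_k-e_l$ for $l<k\le N$, as
$\om_1,\dots,\om_d$.

\medskip
{\bf Assumption 2}: The numbers $\om_1,\dots,\om_d$ are positive and
distinct. No sum of them, with repetitions allowed, equals $m$.

\medskip
Put $\om_{-i}=-\om_i$. For a multi-index
$\al=(\al_i)_{i=\pm1,\dots,\pm d}$ let $|\al|=\sum\al_i$,
$\al\cdot\om=\sum\al_i\om_i$ and $|\al|_\om=\sum\al_i|\om_i|$. The unit
multi-indices are denoted by $1_i$. Let $\sN=\{\al:|\al|_\om<m\}$, let
$\sM$ be the set of componentwise minimal elements of the complement of
$\sN$, and let $\sM_\Omega=\{\al\in\sM:\al\cdot\om=\Omega\}$. These sets
are finite. In Lemma~\ref{profile} a finite recursion assigns a source
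$G_\al\in Z$ to each $\al\in\sM$. The last assumption is the nonlinear
Fermi golden rule.

\medskip
{\bf Assumption 3}: For each $\Omega>m$, the vectors
$\Gamma(\Omega)(1+B\cR(\Omega))^{-1}G_\al$, $\al\in\sM_\Omega$, are
linearly independent.

\medskip
Our results are the following.

\begin{theorem}[Asymptotic stability]\label{thm1}
Let $\Phi$ be a non-degenerate ground state satisfying Assumptions 1--3.
Let $u$ solve \eqref{H} with $u_0^*u_0=1$, and suppose that
$\e:=\min_{\Theta\in U(N)}\norm{u_0-\Phi\Theta}_{H^1}$ is sufficiently
small. Then there are $\Phi_\infty,\eta_+\in H^1(\R^3)^N$ and
$\Theta\in C^1(\R;U(N))$ such that
\begin{equation}\label{asym}
 \norm{u(t)-\Phi_\infty\Theta(t)-e^{it\Delta}\eta_+}_{H^1}\to0
 \qquad(t\to\infty).
\end{equation}
The entries $\phi_{\infty,j}$ of $\Phi_\infty$ are mutually orthogonal
real eigenfunctions of $-\Delta+V+w*\rho_{\Phi_\infty}$. The numbers
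$1-\norm{\phi_{\infty,j}}_{L^2}^2$ are the eigenvalues of
$\eta_+^*\eta_+$, and
\[
 \norm{\Phi_\infty-\Phi}_{H^1}\lec\e^2,\qquad
 \norm{\eta_+}_{H^1}\sim\e .
\]
\end{theorem}

In particular $\rho_{u(t)}\to\rho_{\Phi_\infty}$ in $L^p$ for $1<p\le3$,
and every small perturbation which leaves the orbit of $\Phi$ causes some
ionization.

For a single orbital, that is, for scalar nonlinear Schr\"odinger
equations, asymptotic stability goes back to Soffer and Weinstein
\cite{SW1} and Buslaev and Perelman \cite{BP}. The golden rule mechanism
is due to Sigal \cite{Si}, see also \cite{BP,SW2}. Small solitary waves
were treated in the energy space by Gustafson, Nakanishi and Tsai
\cite{GNT}. Large ones with general internal modes were treated by
Cuccagna \cite{Cu}, Bambusi \cite{Ba} and Cuccagna and Maeda \cite{CM2}.
Comech and Cuccagna \cite{CC} allow an $SU(2)$ symmetry, for solitary
waves built from one scalar profile. We know of no earlier asymptotic
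stability theorem for a ground state with several orbitals and an
interaction which is not small.

\begin{theorem}[Genericity]\label{thm2}
There is a residual subset of $\cS\times\cS_e$ such that, for $(V,w)$ in
this set and for every $N\ge1$, every non-degenerate ground state
satisfies Assumptions 1--3, and hence the conclusions of
Theorem~\ref{thm1}.
\end{theorem}

In \cite{Cu,Ba,CM2,CC} the analogues of these assumptions are
hypotheses; see the survey \cite{CM3}. For linear Schr\"odinger
operators, the generic absence of embedded eigenvalues is studied in
\cite{AHS}. In \cite{CM1} the golden rule for small solutions is reduced
to a simpler condition by varying the higher Taylor coefficients of the
nonlinearity. Here the nonlinearity is cubic, and we obtain the golden
rule at every order by varying only $V$ and $w$.

\medskip
\noindent{\bf Remarks:}
The new difficulty for $N\ge2$ comes from the holes left by the escaping
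charge. They are described by a Hermitian matrix whose off-diagonal
entries oscillate with frequencies $e_k-e_l$. These oscillations are not
damped by the linearized equation, even when their frequencies lie in the
continuous spectrum, and so they must be controlled nonlinearly. We treat
them together with the internal modes by means of a refined profile, a
notion due to Cuccagna and Maeda \cite{CM1,CM2}. We then use the golden
rule as an observability inequality, proved by Plancherel's theorem in
time as in control theory (cf.\ \cite{BZ}): the mass of the emitted wave
controls the oscillations in $L^2_t$. The rotation of the frame is
handled by a kernel comparison due to Beceanu \cite{Be}. As in
\cite{GNT}, the endpoint Strichartz estimate replaces decay rates, and
the parameters of the bound state converge because their change is
quadratic in the radiation. Here this is true of the eigenvalues of the
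hole matrix.

The theorems do not cover Coulomb potentials or exchange terms. A generic
$w$ is not radial, and for a prescribed pair $(V,w)$ the assumptions
remain to be checked.


\section{Preliminaries}

We use the following facts about the free equation in $\R^3$. The first
is the local decay estimate
\begin{equation}\label{decay}
 \norm{e^{it\Delta}}_{Z\to Z'}\lec\LR{t}^{-3/2}.
\end{equation}
The second is the endpoint Strichartz estimate \cite{KT}: if
$i\pd_t\eta=-\Delta\eta+f$ and $k=0$ or $1$, then
\begin{equation}\label{Str}
 \norm{\eta}_{L^\infty_tH^k\cap L^2_tW^{k,6}}\lec
 \norm{\eta(0)}_{H^k}+\norm{f}_{L^2_tW^{k,6/5}}.
\end{equation}
The third is the limiting absorption principle \cite{Ag,JK}. The
operator $R_0(\lambda):Z\to Z'$ is compact and norm continuous in
$\lambda\in\R$, and tends to $0$ as $|\lambda|\to\infty$. The operator
$\nabla R_0(\lambda):Z\to Z'$ is uniformly bounded. For $\lambda>0$,
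$1+UR_0(\lambda)$ is invertible on $Z$. If $\lambda>0$, $f\in Z$ and
$\widehat f$ vanishes on the sphere $|\xi|^2=\lambda$, then
$\LR{x}^3R_0(\lambda)f\in L^2$. Finally, by the trace theorem
$\Gamma(\tau)$ is uniformly bounded and strongly continuous on $Z$.

We write $\Sigma^k=\LR{x}^{-4}H^k$, $\sigma_3(X,Y)=(X,-Y)$ and
$J(X,Y)=(\bar Y,\bar X)$.

\begin{lemma}[Choice of frame]\label{frame}
If $\e$ is small, then $\cE(u_0)-\cE(\Phi)\sim\e^2$, and
$u(t)=v(t)\Theta(t)$ for all $t$, where $\Theta\in C^1(\R;U(N))$, the
matrix $S=\Phi^*v$ is Hermitian, and $\norm{v-\Phi}_{H^1}\lec\e$. The
Hermitian matrix $K=i\dot\Theta\Theta^*$ satisfies
\begin{equation}\label{veq}
 i\pd_tv=(H+\cU)v-vK,\qquad S(K-\Lambda)+(K-\Lambda)S=M+M^*,
\end{equation}
where $\cU=w*(\rho_v-\rho_\Phi)$ and $M=\Phi^*\cU v$. In particular
$|K-\Lambda|\lec\e$.
\end{lemma}

\begin{proof}
As long as $u$ is near $\Phi\,U(N)$, take the polar decomposition
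$\Phi^*u=S\Theta$ and put $v=u\Theta^*=\Phi S+Q$, with $Q=P^\perp v$.
Then $S^2=1-Q^*Q$, so $\norm{Q}_{H^1}$ is comparable to the distance from
$u$ to the orbit. Moreover $\Tr v^*Hv=\Tr\Lambda+(Q,DQ)$, and therefore
\begin{align*}
 \cE(u)-\cE(\Phi)&=(Q,DQ)+\tfrac12(\rho_v-\rho_\Phi,\cU)\\
 &=(\Re Q,(D+2W)\Re Q)+(\Im Q,D\Im Q)+O(\norm{Q}_{L^2}^3)
 \sim\norm{Q}_{H^1}^2
\end{align*}
by \eqref{gs}. Conservation of energy and continuity give
$\norm{Q}_{H^1}\sim\e$ for all time. The equation for $v$ follows from
\eqref{H}. Applying $\Phi^*$ to it gives $i\dot S=\Lambda S+M-SK$. The
left side is anti-Hermitian, which gives the second identity.
\end{proof}

The second identity in \eqref{veq} determines $K$ as an analytic function
of $v$. So \eqref{veq} is an autonomous equation for $v$ near $\Phi$ with
$\Phi^*v$ Hermitian, and it makes sense without the constraint $v^*v=1$.
Put $r=v-\Phi$ and $s=S-1$, and split $M=M_1+M_2$, where
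\[
 M_1=\Phi^*\big(w*(\Phi\cdot(r+\bar r))\big)\Phi,\qquad
 M_2=\Phi^*\big(\cU r+(w*|r|^2)\Phi\big).
\]
Then $\bfr=(r,\bar r)$ solves
\begin{equation}\label{req}
 i\pd_t\bfr=\cA\bfr+\cN(\bfr),\qquad \cN=(\cN_1,-\bar\cN_1),
\end{equation}
where
\begin{gather}
 \cN_1=\cU r+(w*|r|^2)\Phi-r(K-\Lambda)-\Phi(K-\Lambda-M_1),\label{N1}\\
 2(K-\Lambda-M_1)=M_2+M_2^*-s(K-\Lambda)-(K-\Lambda)s.\label{K2}
\end{gather}
We complexify by treating $(r,\bar r)$ as an element $(X,Y)$ of
$\cX=\{(X,Y):\Phi^*X=(\Phi^*Y)^T\}$, with $s=\Phi^*X$. The \emph{density}
of $(X,Y)$ is $\vr=\Phi\cdot(X+Y)$. The linear operator $\cA$ maps $s$ to
$[\Lambda,s]$, and
\begin{equation}\label{A}
 P^\perp\cA(X,Y)=\big(DX+P^\perp(w*\vr)\Phi,\ -DY-P^\perp(w*\vr)\Phi\big).
\end{equation}
Thus $\cA=\cL$ on $\{s=0\}$. The map $\cN$ is holomorphic near $0$ in
each $\cX\cap\Sigma^k$ and vanishes to second order. Both $\cA$ and $\cN$
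anticommute with $J$.

\begin{lemma}[The linearized operator]\label{lin}
Under Assumption 1, the spectrum of $\cL$ outside its essential spectrum
consists of $0$, with eigenspace $\Ran P$, and finitely many real
semisimple eigenvalues $\pm\nu_a$. Let $\Pi$ be the Riesz projection onto
all of these, and put $\tilde B=B-i\Pi$. Then
$(1+\tilde B\cR(\tau))^{-1}$ exists on $Z$, and is continuous and
uniformly bounded for $\tau\in\R$. If $\tau\ge m$ and $\Pi G=0$, then
$(1+\tilde B\cR(\tau))^{-1}G=(1+B\cR(\tau))^{-1}G$.
\end{lemma}

\begin{proof}
On $\Ran P^\perp$ the operator $\sigma_3\cL$ is positive by \eqref{gs},
and $\cL$ is symmetric for the inner product $(\sigma_3\cL\,\cdot,\cdot)$.
So its eigenvalues there are real, nonzero and semisimple. Conjugation by
$J$ shows that they come in pairs, and that Assumption 1 also holds for
$\tau\le-m$. They cannot accumulate at $\pm m$, because $1+B\cR(\tau)$ is
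invertible near these points. Thus $\Pi$ has finite rank and a Schwartz
kernel.

Let $(1+\tilde B\cR(\tau))\bff=G$ with $\Pi G=0$. Then
$\Psi=\cR(\tau)\bff$ solves $(\cL-i\Pi-\tau)\Psi=G$. Applying $\Pi$ gives
$\Pi\Psi=0$, so $(1+B\cR(\tau))\bff=G$. If $G=0$ it follows that
$\bff=0$: for $|\tau|\ge m$ this is Assumption 1, and for $|\tau|<m$ we
have $\Psi\in\ker(\cL-\tau)\subset\Ran\Pi$. The Fredholm alternative and
the decay of $\cR(\tau)$ complete the proof.
\end{proof}

The space $\ker\Pi$ lies in $\{s=0\}$ and is invariant under $\cA$. For
$|\tau|<m$, Fredholm theory shows that $\cL-\tau$ is invertible from
$\Sigma^3\cap\ker\Pi$ to $\Sigma^1\cap\ker\Pi$. On the finite-dimensional
space $\Pi\cX$ the operator $\Pi\cA$ is block triangular, with
eigenvalues $e_k-e_l$ and $\pm\nu_a$. By Assumption 2 it has a basis of
eigenvectors $E_i$ and $E_{-i}=JE_i$ with eigenvalues $\pm\om_i$, and
$E^0_1,\dots,E^0_N$ with eigenvalue $0$. We take the $s$-component of
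$E_j^0$ to be the $j$-th diagonal matrix unit. We identify
$\sum n_jE^0_j+\sum y_iE_i$ with $z=(n,y)$, and call $z$ \emph{real} if
$n\in\R^N$ and $y_{-i}=\bar y_i$. Finally, we put
\[
 q=(q_\al)_{\al\in\sM},\qquad q_\al=y^\al .
\]

\begin{lemma}[Refined profile]\label{profile}
Under Assumptions 1 and 2 there are holomorphic maps
$\Psi(z)\in\cX\cap\Sigma^3$ and $F(z)\in\Pi\cX$, defined near $z=0$ and
vanishing there, and vectors $G_\al\in\Sigma^1\cap\ker\Pi$,
$\al\in\sM$, with the following properties.

{\rm(a)} $\Pi\Psi(z)=z+O(|z|^2)$.

{\rm(b)} The $y_i$-component of $F$ is $\om_iy_i+O(|z|^2)$, and its
Taylor series in $y$ contains only monomials $y^\gamma$ with
$\gamma\cdot\om=\om_i$.

{\rm(c)} With $Gq=\sum_{\al\in\sM}q_\al G_\al$, we have in $\Sigma^1$
\begin{equation}\label{inv}
 \cA\Psi+\cN(\Psi)-\Psi'(z)F=Gq+O(|z||q|).
\end{equation}

{\rm(d)} For real $z$ we have $J\Psi=\Psi$ and $JGq=-Gq$. For $n\in\R^N$
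we have $\Psi(n,0)=(v_n-\Phi,v_n-\Phi)$, where $v_n$ is a real stationary
solution of \eqref{veq}.
\end{lemma}

\begin{proof}
We look for $\Psi=\sum\Psi_\al(n)y^\al$ and $F=\sum F_\al(n)y^\al$, with
$\al\in\sN\cup\sM$, by induction on $|\al|$. Let $\cX_\al$ be the
eigenspace of $\Pi\cA$ for $\al\cdot\om$, which may be trivial. We
require $F_\al\in\cX_\al$.

\emph{Degree $0$.} For real $v$, the stationary equation consists of the
real antisymmetric matrix equation $\Lambda S+M-SK=0$ and an equation in
$\Ran P^\perp$. Its linearization in the off-diagonal part of $s$ and in
$Q$ is triangular, with invertible diagonal blocks $[\Lambda,\cdot]$ and
$D+2W$. The implicit function theorem gives solutions $v_n$, analytic in
the diagonal $n$ of $s$. This defines $\Psi_0(n)$, and we take $F_0=0$.
Since $\pd_{n_j}\Psi_0(0)\in\ker\cA$, we have
$\Pi\pd_{n_j}\Psi_0(0)=E_j^0$. Put $\cA(n)=\cA+\cN'(\Psi_0(n))$.

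\emph{Degree $1$.} If $|\om_i|<m$, then $\om_i$ is a simple isolated
eigenvalue of $\cA$. Let $\om_i(n)$ be the nearby eigenvalue of $\cA(n)$,
and let $\Psi_{1_i}(n)$ be the eigenvector whose projection has
$y_i$-coordinate $1$. If $|\om_i|>m$, then $1_i\in\sM$, and we put
$\om_i(n)=\om_i$, $\Psi_{1_i}=E_i$ and $G_{1_i}=(\cA-\om_i)E_i$. In both
cases $F_{1_i}=\om_i(n)E_i$.

\emph{Higher degree.} For $|\al|\ge2$, the coefficient of $y^\al$ on the
left of \eqref{inv} is
\begin{equation}\label{hom}
 (\cA(n)-\al\cdot\om(n))\Psi_\al-\Psi'(n,0)F_\al+N_\al(n).
\end{equation}
Since $F_0=0$, the term $N_\al$ involves only coefficients of lower
degree. We require that $\Pi\Psi_\al$ have no component in $\cX_\al$. At
$n=0$, the vanishing of the $\Pi$-component of \eqref{hom} then
determines $\Pi\Psi_\al$ and $F_\al$ uniquely.

If $\al\in\sN$, then $|\al\cdot\om|<m$, and the vanishing of the other
component determines $(1-\Pi)\Psi_\al$. So the linear map acting on
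$(\Psi_\al,F_\al)$ in \eqref{hom} is invertible at $n=0$, and hence for
small $n$. We choose $(\Psi_\al,F_\al)$ so that \eqref{hom} vanishes for
all small $n$. If $\al\in\sM$, we take $\Psi_\al\in\Pi\cX$ and $F_\al$
independent of $n$, so that the $\Pi$-component vanishes at $n=0$. We
define $G_\al$ to be the resulting value of \eqref{hom} at $n=0$.

The left side of \eqref{inv} now contains no $y^\al$ with $\al\in\sN$.
Every other monomial is divisible by some $q_\al$, and (c) follows. The
symmetry in (d) follows from the uniqueness at each step.
\end{proof}

Rescaling the $E_i$ multiplies each $G_\al$ by a nonzero constant, so
Assumption 3 does not depend on their normalization.

Call $\al$ \emph{positive} if $\al_i=0$ for all $i<0$. For $\al\in\sM$ we
have $|\al|_\om-|\om_i|<m$ whenever $\al_i\ne0$. Hence $\al\cdot\om>m$ if
and only if $\al$ is positive. Replacing each $y_{-i}$ by $y_i$ preserves
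$\sM$ and, for real $z$, the modulus of $y^\al$. Therefore
\begin{equation}\label{pos}
 |q|\sim\sum_{\Omega>m}\sum_{\al\in\sM_\Omega}|q_\al|
 \qquad\text{for real }z .
\end{equation}


\section{Asymptotic stability}

Here we prove Theorem~\ref{thm1}. We derive the equations for the
radiation and for $q$ in Subsection~\ref{ss:eq}, bound both in $L^2_t$ in
Subsection~\ref{ss:L2}, and pass to the limit in
Subsection~\ref{ss:lim}.

\subsection{The equations}\label{ss:eq}

By Lemma~\ref{profile}(a) and the inverse function theorem, there is a
unique small real $z(t)$, of class $C^1$, such that
\[
 \bfr=\Psi(z)+\bfeta,\qquad \bfeta=(\eta,\bar\eta),\qquad \Pi\bfeta=0 .
\]
Lemma~\ref{frame} gives $|z|+\norm{\eta}_{H^1}\lec\e$ for all time. Let
$\psi$ be the first component of $\Psi(z)$. We write $\{\,\cdot\,\}$ for
the value of a quantity at $r=\psi+\eta$ minus its value at $r=\psi$.
Since $w$ is a Schwartz function, the Young and H\"older inequalities
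give
\[
 \norm{\cU}_{W^{1,3/2}}\lec\e,\qquad
 \norm{\{\cU\}}_{W^{1,\infty}}\lec\norm{\eta}_{L^6},\qquad
 \norm{\{w*|r|^2\}}_{W^{1,\infty}}\lec\e\norm{\eta}_{L^6}.
\]
We have $\{s\}=0$, $\{\cU r\}=\cU\eta+\{\cU\}\psi$ and
$\{r(K-\Lambda)\}=\eta(K-\Lambda)+\psi\{K\}$. By \eqref{veq} and
\eqref{K2}, $|\{K\}|\lec\norm{\eta}_{L^6}$ and
$|\{K-M_1\}|\lec\e\norm{\eta}_{L^6}$. Thus \eqref{N1} gives
\begin{equation}\label{Nest}
 \norm{\{\cN_1\}+\eta(K-\Lambda)}_{W^{1,6/5}}\lec\e\norm{\eta}_{W^{1,6}}.
\end{equation}
Subtracting \eqref{inv} from \eqref{req}, we get
\[
 i\pd_t\bfeta+\Psi'(z)(i\dot z-F)=\cL\bfeta+\{\cN\}+Gq+O(\e|q|).
\]
Apply $\Pi$, which annihilates $\pd_t\bfeta$, $\cL\bfeta$ and $Gq$. This
yields
\begin{equation}\label{zeq}
 |i\dot z-F(z)|\lec\e(\norm{\eta}_{W^{1,6}}+|q|).
\end{equation}
Since $B\bfeta=\tilde B\bfeta$, the equation for $\eta$ becomes
\begin{equation}\label{etaeq}
\begin{gathered}
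 i\pd_t\eta=-\Delta\eta-\eta K+f+h,\qquad
 \bff:=(f,-\bar f)=\tilde B\bfeta+Gq,\\
 \norm{h}_{W^{1,6/5}}\lec\e(\norm{\eta}_{W^{1,6}}+|q|).
\end{gathered}
\end{equation}
The term $\eta K$ disappears in the original frame:
\begin{equation}\label{Duh}
 \eta(t)\Theta(t)=e^{it\Delta}\eta(0)\Theta(0)
 -i\int_0^te^{i(t-t')\Delta}(f+h)(t')\Theta(t')\,dt' .
\end{equation}

Next we differentiate $q_\al$. By Lemma~\ref{profile}(b), the vector
field $F$ produces monomials $y^\beta$ with $\beta=\al-1_i+\gamma$ and
$\gamma\cdot\om=\om_i$. Then $\beta\cdot\om=\al\cdot\om$ and
$|\beta|_\om\ge|\al|_\om>m$. So either $\beta\in\sM$ or
$|y^\beta|\lec\e|q|$. With \eqref{zeq} we obtain, for some constants
$c_{\al\beta}$,
\begin{equation}\label{qeq}
 i\dot q_\al=(\al\cdot\om)q_\al
 +\sum_{\beta\in\sM_{\al\cdot\om},\ |\beta|>|\al|}c_{\al\beta}q_\beta
 +O\big(\e(\norm{\eta}_{W^{1,6}}+|q|)\big).
\end{equation}

\subsection{Square integrability in time}\label{ss:L2}

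Fix $T>0$, and set $f$, $\bff$ and $q$ equal to zero outside $[0,T]$. Put
\[
 \Xi=\norm{\eta}_{L^2(0,T;W^{1,6})}+\norm{f}_{L^2_tZ}+\norm{q}_{L^2_t},
 \qquad \vartheta=\e+\e^{1/4}\Xi .
\]
We have $\Xi<\infty$ by the local theory. We shall prove that
$\Xi\lec\vartheta$, uniformly in $T$. The Fourier transform in time is
$\cF g(\tau)=\int e^{i\tau t}g(t)\,dt$.

\medskip\noindent{\bf (I) The emitted wave.}
Since $i\dot\Theta=K\Theta$ and $|K-\Lambda|\lec\e$, we have
\begin{equation}\label{rot}
 |\Theta(t')\Theta(t)^*-e^{i(t-t')\Lambda}|\lec\min(1,\e|t-t'|),\qquad
 \int_\R\frac{\min(1,\e|t|)}{\LR{t}^{3/2}}\,dt\lec\e^{1/2}.
\end{equation}
Define
\[
 p=\int e^{-it\Delta}f(t)e^{-it\Lambda}\,dt,\qquad
 p_\Theta=\int e^{-it\Delta}f(t)\Theta(t)\,dt .
\]
By \eqref{Duh} at $t=T$, the bound $\norm{\eta}_{L^2}\lec\e$ and
\eqref{Str}, we have $\norm{p_\Theta}_{L^2}\lec\e+\e\Xi$. Moreover
\[
 \norm{p_\Theta}_{L^2}^2-\norm{p}_{L^2}^2=\iint\Big(f(t),\,
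 e^{i(t-t')\Delta}f(t')\big[\Theta(t')\Theta(t)^*-e^{i(t-t')\Lambda}\big]
 \Big)\,dt\,dt',
\]
which is $O(\e^{1/2}\Xi^2)$ by \eqref{decay} and \eqref{rot}. Now
$\widehat p_j(\xi)$ is the space-time Fourier transform of $f_j$ at
$\tau=|\xi|^2-e_j$. Using polar coordinates in $\xi$, we conclude that
\begin{equation}\label{emit}
 \norm{\Gamma(\tau)\cF\bff(\tau)}_{L^2_\tau}\sim\norm{p}_{L^2}
 \lec\vartheta .
\end{equation}

\medskip\noindent{\bf (II) The source.}
Let $\cT\bff(t)=-i\int_{-\infty}^te^{-i(t-t')\cL_0}\bff(t')\,dt'$. By
\eqref{decay}, this is a convolution with an integrable kernel from $Z$
to $Z'$, and its symbol is $-\cR(\tau)$. Its first component is
\[
 -i\int_{-\infty}^te^{i(t-t')\Delta}f(t')e^{i(t-t')\Lambda}\,dt',
\]
and its second component is the complex conjugate. By \eqref{Duh},
\eqref{decay}, \eqref{Str} and \eqref{rot},
\[
 \norm{\bfeta-\cT\bff}_{L^2(0,T;Z')}\lec\e+\e^{1/2}\Xi .
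\]
For $t<0$ we have $\cT\bff=0$. For $t>T$ its first component is
$-ie^{it\Delta}p\,e^{it\Lambda}$, whose norm in $L^2_tZ'$ is
$O(\vartheta)$ by \eqref{Str} and \eqref{emit}. Hence
$\bff-\tilde B\cT\bff=Gq+O(\vartheta)$ in $L^2(\R;Z)$. By
Lemma~\ref{lin} and Plancherel's theorem,
\begin{equation}\label{fq}
 \cF\bff(\tau)=(1+\tilde B\cR(\tau))^{-1}G\,\cF q(\tau)+O(\vartheta)
 \qquad\text{in }L^2(\R;Z).
\end{equation}

\medskip\noindent{\bf (III) The oscillations.}
Choose $\sigma>0$, independent of $\e$, so that the intervals
$I_\Omega=[\Omega-\sigma,\Omega+\sigma]$ with $\sM_\Omega\ne\emptyset$
are disjoint. By Assumption 3, Lemma~\ref{lin} and continuity, we may
also arrange that, for $\Omega>m$ and $\tau\in I_\Omega$,
\begin{equation}\label{obs}
 \Big\|\Gamma(\tau)(1+\tilde B\cR(\tau))^{-1}
 \sum_{\al\in\sM_\Omega}c_\al G_\al\Big\|\gtrsim|c| .
\end{equation}
Take the Fourier transform of \eqref{qeq}. The jumps of $q$ at $t=0$ and
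$t=T$ contribute a function of $\tau$ bounded by $C\e$. Dividing by
$\tau-\al\cdot\om$ and using downward induction on $|\al|$, we get
\begin{equation}\label{loc}
 \norm{\cF q_\al}_{L^2(\R\setminus I_{\al\cdot\om})}\lec\e+\e\Xi
 \qquad(\al\in\sM).
\end{equation}
Let $\Omega>m$. Apply $\Gamma(\tau)$ to \eqref{fq} and restrict to
$I_\Omega$. The left side is $O(\vartheta)$ by \eqref{emit}, and so are
the terms with $\al\notin\sM_\Omega$, by \eqref{loc}. Then \eqref{obs}
gives $\norm{\cF q_\al}_{L^2(I_\Omega)}\lec\vartheta$ for
$\al\in\sM_\Omega$. Together with \eqref{loc}, \eqref{pos} and
\eqref{fq}, this shows that
\[
 \norm{q}_{L^2_t}+\norm{f}_{L^2_tZ}\lec\vartheta .
\]

\medskip\noindent{\bf (IV) The radiation.}
In \eqref{Duh}, estimate the contribution of $f\Theta$ by Plancherel's
theorem and the uniform bounds on $R_0$ and $\nabla R_0$. Estimate the
other terms by \eqref{Str}. This gives
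$\norm{\eta}_{L^2_tZ'}+\norm{\nabla\eta}_{L^2_tZ'}\lec\vartheta$ on
$[0,T]$. The formula for $\bff$ in \eqref{etaeq} then gives
$\norm{f}_{L^2_tW^{1,6/5}}\lec\vartheta$, and \eqref{Str} gives
$\norm{\eta}_{L^2_tW^{1,6}}\lec\vartheta$.

We have proved that $\Xi\lec\e+\e^{1/4}\Xi$. For small $\e$ we obtain,
letting $T\to\infty$,
\begin{equation}\label{glob}
 \norm{\eta}_{L^2_tW^{1,6}}+\norm{q}_{L^2_t}
 +\norm{f+h}_{L^2_tW^{1,6/5}}\lec\e\qquad\text{on }[0,\infty).
\end{equation}

\subsection{Convergence}\label{ss:lim}

By \eqref{Duh}, \eqref{Str} and \eqref{glob},
$e^{-it\Delta}\eta(t)\Theta(t)$ converges in $H^1$ to some $\eta_+$ with
$\norm{\eta_+}_{H^1}\lec\e$. The function $q$ is square integrable and
Lipschitz, so it tends to $0$. Some power of each $y_i$ is a component of
$q$. Hence $y(t)\to0$, and $v(t)=v_{n(t)}+\eta(t)+o(1)$ in $H^1$.

It remains to prove that $n(t)$ converges. The stationary solution
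satisfies $(-\Delta+V+w*\rho_{v_n})v_n=v_nK_n$, where $K_n$ is real,
symmetric and close to $\Lambda$. Let $O_n=1+O(|n|)$ be the orthogonal
matrix which diagonalizes $K_n$. The entries of $v_nO_n$ are
eigenfunctions with distinct eigenvalues, so they are orthogonal. Their
squared norms $\mu_j(n)$ are the eigenvalues of $v_n^*v_n$. Since
$\mu_j(n)=1+2n_j+O(|n|^2)$, the map $n\mapsto\mu(n)$ is a diffeomorphism
near $0$.

Now $\eta(t)\to0$ weakly, and the $v_n$ lie in a compact set. Therefore
\[
 1=v^*v=v_{n(t)}^*v_{n(t)}+\Theta(t)\,\eta_+^*\eta_+\,\Theta(t)^*+o(1).
\]
So every limit point of $\mu(n(t))$ is an ordering of the eigenvalues of
$1-\eta_+^*\eta_+$. A bounded continuous path with finitely many limit
points converges. Thus $n(t)\to n_\infty$, with
$|n_\infty|\lec\norm{\eta_+}_{L^2}^2$. This proves \eqref{asym} with
$\Phi_\infty=v_{n_\infty}O_{n_\infty}$, after replacing $\Theta$ by
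$O_{n_\infty}^T\Theta$.

Finally, $e^{it\Delta}\eta_+\to0$ in $L^4$, so \eqref{asym} gives
$\cE(u_0)=\cE(\Phi_\infty)+\norm{\nabla\eta_+}_{L^2}^2$. By
Lemma~\ref{frame},
$\e^2\lec\cE(u_0)-\cE(\Phi)\lec\norm{\eta_+}_{H^1}^2$. \qed


\section{Genericity}

We turn to Theorem~\ref{thm2}. The main device is to add distant bumps to
$w$ while keeping $H$ fixed. Through such a bump, an oscillation of the
density near the origin acts on the tail of $\phi_N$, where the dynamics
is free and the emitted wave can be computed. The perturbations have the
form
\begin{equation}\label{bump}
 w^L(x)=\sum_kg_k(x-La_k),\qquad L\gg1 .
\end{equation}
Here the sum is finite, the $g_k\in C_c^\infty$ are real, and the
$a_k\in S^2$ are distinct. With each $(g,a)$ we include
$(g(-\,\cdot),-a)$, so that $w^L$ is even.

We write $\ka=\sqrt m$ and $\tilde g(\xi)=\int e^{\xi\cdot x}g(x)\,dx$.
For compactly supported $U$, Lemma~\ref{tail} in the Appendix gives
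$|\Phi|\lec\LR{x}^{-1}e^{-\ka|x|}$ and
\begin{equation}\label{tailN}
 Le^{\ka L}\phi_N(La+x)\to A(a)e^{-\ka a\cdot x}\qquad(L\to\infty),
\end{equation}
where $A\not\equiv0$ is real analytic on $S^2$. The left side is bounded
by $C\LR{x}e^{-\ka a\cdot x}$.

\subsection{Reduction to the mean-field potential}\label{ss:red}

Fix $N$. Let $\cO$ be the open set of $(U,w)\in\cS\times\cS_e$ for which
$-\Delta+U$ has at least $N$ negative eigenvalues and \eqref{gs} holds.
Write $\rho[U]=\rho_\Phi$. Every non-degenerate ground state comes from a
point of $\cO$, because its orbitals decay exponentially.

The map $(U,w)\mapsto(V,w)=(U-w*\rho[U],w)$ is a local homeomorphism on
$\cO$. Indeed, to invert it we solve $\rho-\rho[V+w*\rho]=0$ in $L^1$.
The derivative in $\rho$ is
$\vr\mapsto\vr+2\Phi\cdot D^{-1}P^\perp(w*\vr)\Phi$. It is invertible
because $1+2D^{-1}W$ is invertible on $\Ran P^\perp$. So the implicit
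function theorem applies. The solution $\rho$ has locally uniform
exponential decay, which gives continuity of $U=V+w*\rho$ in $\cS$.

Since $\cO$ is second countable, this map takes nowhere dense sets to
meagre sets. So it suffices to show that \emph{every nonempty open set
$\cO'\subset\cO$ contains a nonempty open set on which Assumptions 1--3
hold}. We shrink $\cO'$ a finite number of times, and keep its name.
Pairs in $C_c^\infty\times C_c^\infty$ are dense in it at every stage.

First, by scaling $U$ and using Fredholm theory, we may assume that
$1+UR_0(0)$ is invertible on $\cO'$, and that the number of negative
eigenvalues of $H$ is constant. A multiple eigenvalue splits at first
order under a suitable change of $U$, so we may assume that all of them
are simple. Suppose that a nontrivial relation $\sum l_je_j=0$ among them
held on an open set. Differentiating at a compactly supported $U$ would
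give $\sum l_j\phi_j^2=0$. This is impossible, since by Lemma~\ref{tail}
the eigenfunctions have different exact decay rates. Hence \emph{any
finite set of such relations can be excluded by shrinking $\cO'$}. We
now exclude those with integer coefficients and $\sum|l_j|\le4$.

\subsection{Embedded eigenvalues and resonances}

A \emph{wave} of frequency $\tau>0$ is a nonzero solution $\Psi=(X,Y)$ of
$(\cA-\tau)\Psi=0$ with $P^\perp\Psi=\cR(\tau)\bff$ and
$\bff=(f,f')\in Z$. By \eqref{A}, this means that
\begin{equation}\label{wave}
 [\Lambda,s]=\tau s,\qquad
 (1+B\cR(\tau))\bff=-P^\perp\cA(\Phi s,\Phi s^T).
\end{equation}
For $\tau<m$, waves are eigenvectors. For $\tau>m$, we call the wave
\emph{silent} if $\widehat f_N$ vanishes on the sphere
$|\xi|^2=\tau-m$.

\emph{Every wave has nonzero density.} Suppose that $\vr=0$. Then
$(H-e_j-\tau)P^\perp X_j=0$ and $(D+\tau)P^\perp Y=0$. So $P^\perp Y=0$,
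and $P^\perp X_j$ is zero or an eigenfunction of $H$ with negative
eigenvalue $e_j+\tau$. There is at most one pair of negative eigenvalues
with $e_k-e_j=\tau$. Hence $\Psi$ is determined by a single coefficient,
and $\vr$ is a nonzero multiple of $\phi_j\phi_k$. This is a
contradiction, by unique continuation.

If $w$ is replaced by $0$, the same equations show that there is no wave
with $s=0$ and $\tau=m$. Since $B$ is affine in $w$, the analytic
Fredholm theorem shows that $1+B\cR(m)$ becomes invertible after an
arbitrarily small scaling of $w$. We may assume that this holds on
$\cO'$. As $m\ne e_k-e_l$, there are then no waves of frequency $m$.

\begin{lemma}[Removal of silent waves]\label{silent}
There is a point of $\cO'$ at which no wave is silent.
\end{lemma}

\begin{proof}
We test against exponentially growing solutions, as is common in the
study of non-scattering energies (cf.\ \cite{BPS}). Fix a compactly
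supported $(U,w)\in\cO'$, and normalize waves by $|s|+\norm{\bff}_Z=1$.
By \eqref{wave} and the compactness and decay of $\cR(\tau)$, the
normalized waves $(\tau,s,\bff)$ with $\tau\ge m$ form a compact set
$\mathcal K$, on which $\tau>m$. Waves are bounded functions, so
$|\vr|\lec e^{-\ka|x|}$.

For $\lambda=\tau-m$, $\mu\in(4\ka/3,5\ka/3)$ and orthonormal vectors
$a,a'\in\R^3$, let
\[
 \zeta=\mu a+i\sqrt{\lambda+\mu^2}\,a',\qquad\text{so that }\
 \zeta\cdot\zeta=-\lambda .
\]
The analytic map $(\mu,a,a')\mapsto\xi=\zeta-\ka a$ has complex rank
three. Indeed, rotations generate the complex plane
$\{\xi':\xi'\cdot\xi=0\}$, and $\pd_\mu(\xi\cdot\xi)=-2\ka\ne0$. So
the nonzero function $\tilde\vr$, holomorphic for $|\Re\xi|<\ka$, does
not vanish identically on its image. By analyticity, for each wave in
$\mathcal K$ there is a triple $(\mu,a,a')$ with
$A(a)\tilde\vr(\zeta-\ka a)\ne0$. Finitely many triples suffice for all
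of $\mathcal K$. We may take their directions $a$ distinct and not
antipodal. Form \eqref{bump} with these directions, and with a single
even profile $g$ so close to $\delta_0$ that
$\tilde g(\zeta-\ka a)\ne0$ in all these cases. Put
$w_L=w+e^{-\ka L/4}w^L$, so that $w_L\to w$ in $\cS$.

Suppose that $(U,w_L)$ has a normalized silent wave, with frequency
$\tau_L$ and density $\vr_L$, for a sequence $L\to\infty$. By
\eqref{wave}, a subsequence converges to a wave in $\mathcal K$ with
density $\vr$, and $|\vr_L|\lec e^{-\ka|x|}$ uniformly. With
$\lambda=\tau_L-m$ we have
\[
 (H-\lambda)P^\perp X_N=-P^\perp(w_L*\vr_L)\phi_N,
\]
and $P^\perp X_N\in\LR{x}^{-3}L^2\subset L^1$ because the wave is silent.
For $\zeta\cdot\zeta=-\lambda$, let
$\psi_\zeta=e^{\zeta\cdot x}-(H-\lambda-i0)^{-1}(Ue^{\zeta\cdot x})$. It
solves $(H-\lambda)\psi_\zeta=0$ and differs from $e^{\zeta\cdot x}$ by a
bounded function. For imaginary $\zeta$ it is orthogonal to the $\phi_j$,
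and integration by parts gives
\begin{equation}\label{test}
 \int\psi_\zeta\,(w_L*\vr_L)\,\phi_N\,dx=0 .
\end{equation}
By analytic continuation, \eqref{test} holds on the connected set
$\{\zeta\cdot\zeta=-\lambda,\ |\Re\zeta|<2\ka\}$.

Take the triple $(\mu,a,a')$ which belongs to the limiting wave. The
contributions of $w$ and of $\psi_\zeta-e^{\zeta\cdot x}$ to \eqref{test}
are $O(1)$. By \eqref{tailN} and dominated convergence, the bump at $La$
contributes
\[
 e^{-\ka L/4}\,e^{(\mu-\ka)L}L^{-1}
 \big(A(a)\,(\tilde g\tilde\vr)(\zeta-\ka a)+o(1)\big),
\]
which tends to infinity in modulus. A bump at $La_k$ with $a_k\ne a$
contributes exponentially less, because
\[
 \mu a\cdot x-\ka|x|-\ka|x-La_k|
 \le(\mu-\ka)L\,a\cdot a_k-(2\ka-\mu)|x-La_k| .
\]
This contradicts \eqref{test}.
\end{proof}

A wave with $s=0$ and $\tau>m$ is always silent. Indeed
$\bff=-B\cR(\tau)\bff$ and $\sigma_3B$ is symmetric, so
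$\norm{\Gamma(\tau)\bff}^2\sim|\Im(\sigma_3\cR(\tau)\bff,\bff)|=0$. Thus
Assumption 1 holds at the point given by Lemma~\ref{silent}. For each
difference $e_k-e_l>m$ with $k,l\le N$, \eqref{wave} then has a unique
solution up to a factor, and it is not silent. Both properties are open,
so we may assume them on $\cO'$. Under Assumption 2, the wave of
frequency $\om_i>m$ is $E_i-\cR(\om_i)(1+B\cR(\om_i))^{-1}G_{1_i}$, and
$E_i$ is a Schwartz function. So the second property implies that
\begin{equation}\label{auger}
 \Gamma(\om_i)(1+B\cR(\om_i))^{-1}G_{1_i}\ne0\qquad\text{if }\om_i>m .
\end{equation}

\subsection{The frequencies}

By Assumption 1, the number of eigenvalues $\nu_a$ is locally constant.
For an eigenvalue $\nu\in(0,m)$, take a real basis of eigenvectors which
is orthonormal for $(\sigma_3\,\cdot,\cdot)$, with densities $\vr_a$. If
$w$ is changed in the direction $g\in\cS_e$ and $U$ is fixed, the first
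order shifts of $\nu$ are the eigenvalues of the matrix
$(\vr_a,g*\vr_b)$.

If $\nu$ is multiple and this matrix is scalar for all $g$, then
$|\widehat\vr_1|=|\widehat\vr_2|$ and
$\Re(\widehat\vr_1\overline{\widehat\vr_2})=0$ everywhere. Hence
$\widehat\vr_1^{\,2}+\widehat\vr_2^{\,2}=0$, and by analyticity
$\vr_1=\pm i\vr_2$. This is impossible for nonzero real functions. So we
may assume that the $\nu_a$ are simple on $\cO'$.

If $g$ is a Gaussian, every $\nu_a$ increases strictly and the $e_j$ do
not move. This destroys any equality $\nu_a=e_k-e_l$, and any equality
$\al\cdot\om=-e_j$ with $\al$ positive in which some $\nu_a$ occurs. If
no $\nu_a$ occurs, the latter is a relation among the $e_j$ whose
coefficients have sum $1$, and it can be excluded by
Subsection~\ref{ss:red}. Locally only finitely many $\al$ are concerned.
So we may assume that Assumption 2 holds on $\cO'$, that $\sN$ and $\sM$
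are constant, and that $\al\cdot\om\ne-e_j$ for all positive $\al$ and
all $j\le N$.

Finally, consider the set of equalities $\al\cdot\om=\beta\cdot\om$ which
hold for $\al,\beta\in\sN\cup\sM$. Near a point where this set is minimal
it is constant. We restrict $\cO'$ to such a neighborhood. The recursion
of Lemma~\ref{profile} then has the same form throughout $\cO'$, and the
$G_\al$ vary continuously. So Assumption 3 is an open condition for each
of the finitely many classes $\sM_\Omega$. It remains to prove that it is
a dense condition for each class.

\subsection{The Fermi golden rule}

Fix a compactly supported $(U,w)\in\cO'$ and a class $\sM_\Omega$ with
$\Omega>m$. It contains at most one index of degree one. Let $\sM'$ be
the set of the others. By \eqref{auger} we may assume that
$\sM'\ne\emptyset$. All multi-indices below are positive, and all
coefficients are evaluated at $n=0$. The recursion \eqref{hom} for a
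positive index involves only positive indices.

We consider the interactions $w+tw^L$, where $t$ is now a parameter. We
show that the golden rule holds for one very large value of $t$, and then
return to small $t$ by analyticity.

\medskip\noindent{\bf (I) Choice of the bumps.}
For $0<\om_i<m$, let $\Psi_i^0$ be the eigenvector $\Psi_{1_i}$ at $t=0$,
and let $\vr_i\ne0$ be its density. Choose $c>0$ with
$(4c)^2<m-\al\cdot\om$ for all $\al\in\sN$. Then
$|\Psi_i^0|\lec e^{-3c|x|}$ and $|\vr_i|\lec e^{-(\ka+3c)|x|}$. For a
word $I=(i_1,\dots,i_p)$, put $\ka_0=\ka$ and
$\ka_l^2=\ka_0^2-\om_{i_1}-\dots-\om_{i_l}$, and define
\begin{equation}\label{TI}
\begin{split}
 T_I(g_1,\dots,g_p;a,\xi)=\int e^{-i\xi\cdot x}\,
 &(g_p*\vr_{i_p})R_0(-\ka_{p-1}^2)\cdots\\
 &\cdots(g_2*\vr_{i_2})R_0(-\ka_1^2)(g_1*\vr_{i_1})e^{-\ka_0a\cdot x}\,dx .
\end{split}
\end{equation}
For $\al\in\sM'$, let $T_\al(g;a,\xi)$ be the sum of
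$T_I(g,\dots,g;a,\xi)$ over the words in which each letter $i$ occurs
$\al_i$ times. For these words $\ka_l^2>0$ when $l<p$.

Suppose that $\sum c_\al A(a)T_\al(g;a,\xi)=0$ for all real $g$, all $a$
and all $\xi$ with $|\xi|^2=\Omega-m$. Separate the degrees of
homogeneity in $g$ and polarize. Lemma~\ref{chain} then gives $c_\al=0$
for all $\al$. Hence there are finitely many $(g_k,a_k)$ such that
\begin{equation}\label{indep}
 \big(A(a_k)T_\al(g_k;a_k,\cdot)\big)_k,\quad\al\in\sM',\quad
 \text{are linearly independent}
\end{equation}
as tuples of functions on that sphere. This condition is open, so we may
take the $a_k$ distinct and not antipodal. Adding the reflected bumps
preserves \eqref{indep}. This defines $w^L$.

\medskip\noindent{\bf (II) Analyticity.}
Put
\[
 \de=e^{-cL/2},\qquad t_L=\de Le^{\ka L},\qquad
 Z_\pm=e^{\mp c\LR{x}/16}L^2 .
\]
Let $\cA_t$, $\cL_t$, $B_t$, $\Pi_t$ and $\om(t)$ refer to $(U,w+tw^L)$.
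Up to the projections $P^\perp$, the changes in $\cA$ and $B$ have
kernels $\pm t\phi_j(x)w^L(x-x')\phi_l(x')$. On their support
$|x|+|x'|\ge L-C$. So for $0\le t\le t_L$, Schur's test gives
\begin{equation}\label{small}
 \norm{\cA_t-\cA_0}_{Z_-\to Z_+}+\norm{B_t-B_0}_{Z_-\to Z_+}
 \lec t_Le^{-(\ka-c/16)L}\lec\de^{3/4}.
\end{equation}
For large $L$, therefore, \eqref{gs} and Assumptions 1 and 2 hold on all
of $[0,t_L]$. Moreover $\Pi_t$ and $\om(t)$ are analytic in $t$, and stay
within $O(\de^{3/4})$ of their values at $t=0$. An equality
$\al\cdot\om=\beta\cdot\om$ in $\sN\cup\sM$ which holds at $t=0$ holds
for small $t$, and hence for all $t\in[0,t_L]$. One which fails at $t=0$
fails throughout.

By the choice of $c$, the recursion \eqref{hom} can be carried out in
$Z_+$, and with an analytic choice of the $E_i$ the $G_\al(t)\in Z_+$ are
analytic. The operators $\cR(\tau):Z_+\to Z_-$ and $\Gamma(\tau)$ on
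$Z_+$ are analytic in $\tau$ near $\Omega$, because $\Omega\ne-e_j$. So
the Gram determinant of the vectors in Assumption 3 is real analytic on
$[0,t_L]$. \emph{It suffices to show that it is nonzero at $t=t_L$ for
some large $L$.} Indeed it is then nonzero for all small $t>0$, which
proves the required density.

\medskip\noindent{\bf (III) The profile at $t=t_L$.}
From now on $t=t_L$, and $O(\cdot)$ refers to the norm of $Z_+$ unless we
say otherwise. Note that $t^{-1}\le\de^2$. Put $\chi_0=t(\Phi,\Phi)$ and
define recursively, with the unperturbed frequencies,
\[
 j_\al=\sigma_3\sum_{i:\ \al_i\ge1}(w^L*\vr_i)\chi_{\al-1_i},\qquad
 \chi_\al=-\cR(\al\cdot\om)j_\al\qquad(0\ne\al\in\sN).
\]
The first formula also defines $j_\al$ for $\al\in\sM$ with $|\al|\ge2$.
By the decay of $\Phi$ and $\vr_i$, and induction,
\begin{equation}\label{chi}
 |j_\al|,\ |\chi_\al|\lec\de\sum_ke^{-2c|x-La_k|}\qquad(\al\ne0).
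\end{equation}
So these functions are $O(\de^{7/8})$. Their images under $B_0$, $\Pi_0$
and $P$ are $O(\de e^{-cL})$. With \eqref{small} it follows that their
images under $B_t$ and $\Pi_t$ are $O(\de^{3/2})$. Hence
$\chi_\al'=(1-\Pi_t)\chi_\al\in\cX$ satisfies
\begin{equation}\label{approx}
 \chi_\al'=\chi_\al+O(\de^{3/2}),\qquad
 (\cA_t-\al\cdot\om(t))\chi_\al'=-j_\al+O(\de^{3/2}),
\end{equation}
and the same is true with $\om(0)$ in place of $\om(t)$.

By \eqref{A}, $(\cA_t-\om_i(0))\Psi_i^0=P^\perp j_{1_i}$. So
$\Psi_i^0+\chi_{1_i}'$ is an eigenvector of $\cA_t$ up to an error
$O(\de^{3/2})$. The eigenvalue is simple and uniformly isolated.
Therefore, with a suitable normalization of the $E_i$,
\begin{equation}\label{deg1}
 \Psi_{1_i}=\Psi_i^0+\chi_{1_i}+O(\de^{3/2}).
\end{equation}
We claim that for $|\al|\ge2$ we have $t^{1-|\al|}F_\al=O(\de^{3/2})$ and
\begin{equation}\label{claim}
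\begin{aligned}
 &t^{1-|\al|}\Psi_\al=\chi_\al+O(\de^{3/2})&&(\al\in\sN),\\
 &t^{1-|\al|}\Psi_\al=O(\de^{3/2}),\qquad
 t^{1-|\al|}G_\al=j_\al+O(\de^{3/2})&&(\al\in\sM).
\end{aligned}
\end{equation}
The linear maps inverted in \eqref{hom} have uniformly bounded inverses,
by \eqref{small}. In view of \eqref{approx} and
$\Pi_tj_\al=O(\de^{3/2})$, it is enough to prove that
\begin{equation}\label{Nal}
 t^{1-|\al|}N_\al=j_\al+O(\de^{3/2}),
\end{equation}
assuming the claim in lower degrees.

The part of $N_\al$ which comes from $\Psi'(z)F$ consists of products of
$\Psi_\beta$ and $F_\gamma$, with $|\beta|,|\gamma|\ge2$ and
$|\beta|+|\gamma|=|\al|+1$. By induction it contributes $O(\de^{3/2})$ to
\eqref{Nal}. The other part contributes the coefficient of $y^\al$ in
$t\cN(\bfr'/t)$, where
\[
 \bfr'=(X',Y')=\sum_{0<\beta<\al}t^{1-|\beta|}\Psi_\beta y^\beta .
\]
We estimate the terms of \eqref{N1} coefficient by coefficient, up to
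$y^\al$. By \eqref{chi}, \eqref{deg1} and induction, we have
$\bfr'=O(1)$ and, in $L^1$,
\[
 \Phi\cdot(X'+Y')=\sum y_i\vr_i+O(\de^{3/2}),\qquad
 X'\cdot Y'=\sum y_iy_l\,X_i^0\cdot Y_l^0+O(\de^{3/2}),
\]
where $\Psi_i^0=(X_i^0,Y_i^0)$. Therefore, in $L^\infty$,
\[
 \cU=(w^L+t^{-1}w)*\big(\Phi\cdot(X'+Y')+t^{-1}X'\cdot Y'\big)
 =\sum y_i\,w^L*\vr_i+O(\de^{3/2}).
\]
The products $(w^L*\vr_i)\Psi_l^0$, $(w^L*\vr_i)\Phi$ and
$(w^L*(X_i^0\cdot Y_l^0))\Phi$ are $O(e^{-cL})=O(\de^2)$, since their
factors are concentrated a distance $L$ apart. So the first term of
\eqref{N1} contributes the coefficient of $y^\al$ in $\sigma_3\cU\bfr'$,
which is $j_\al+O(\de^{3/2})$. The second term contributes
$\big((w^L+t^{-1}w)*(X'\cdot Y')\big)\Phi=O(\de^{3/2})$. Pairing these
expressions with $\Phi$ and using \eqref{chi}, we see that $M$ and $tM_2$
are $O(\de^{3/2})$. The same holds for the complexifications of $M^*$ and
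$tM_2^*$, in which $X'$ and $Y'$ are exchanged. Since $ts=O(1)$,
\eqref{veq} and \eqref{K2} show that $K-\Lambda$ and $t(K-\Lambda-M_1)$
are $O(\de^{3/2})$. This bounds the last two terms of \eqref{N1}, and
proves \eqref{Nal} and \eqref{claim}.

\medskip\noindent{\bf (IV) The emitted waves.}
Let $\al\in\sM'$ and $\Omega_t=\al\cdot\om(t)$. By \eqref{chi},
$|\cR(\Omega_t)j_\al|\lec\de\sum_k\LR{x-La_k}^{-1}$. With \eqref{small}
this gives $B_t\cR(\Omega_t)j_\al=O(\de/L)$. Then \eqref{claim} yields
\[
 \de^{-1}t^{1-|\al|}(1+B_t\cR(\Omega_t))^{-1}G_\al=\de^{-1}j_\al+o(1)
 \qquad\text{in }Z
\]
as $L\to\infty$. By \eqref{tailN}, $\de^{-1}t\phi_N(La_k+x)$ tends to
$A(a_k)e^{-\ka a_k\cdot x}$. The corresponding limits for $\phi_j$ with
$j<N$ are zero. The terms of $j_\al$ which involve two different bumps
are $O(\de e^{-c'L})$ in $L^1$, for some $c'>0$. So by dominated
convergence, the $N$-th entry of $\de^{-1}\Gamma(\Omega_t)j_\al$ is, up
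to a nonzero constant factor,
\[
 \sum_ke^{-iLa_k\cdot\xi}A(a_k)T_\al(g_k;a_k,\xi)+o(1),\qquad
 |\xi|^2=\Omega_t-m,
\]
and the other entries are $o(1)$.

By the Riemann--Lebesgue lemma on the sphere, the terms with different
$k$ become orthogonal as $L\to\infty$, and each tends weakly to zero.
Hence the Gram matrix of these rescaled vectors converges, and by
\eqref{indep} the limit is positive definite. If $\sM_\Omega$ contains an
index of degree one, its vector converges in norm to the nonzero vector
\eqref{auger}, by \eqref{small}. It therefore becomes orthogonal to the
others. So the Gram determinant at $t_L$ is nonzero for large $L$. This
completes the proof of Theorem~\ref{thm2}. \qed


\section{Appendix: exponential tails}

We prove the two lemmas used in the last section. Both follow from the
formula $e^{-k|x|}/(4\pi|x|)$ for the kernel of $R_0(-k^2)$.

\begin{lemma}[Tails of eigenfunctions]\label{tail}
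Let $U\in C_c^\infty$ be real, and let $\phi\in L^2$ be a nonzero
solution of $(-\Delta+U)\phi=-k^2\phi$, with $k>0$. Then
$|\phi|\lec\LR{x}^{-1}e^{-k|x|}$, and for $a\in S^2$
\[
 Le^{kL}\phi(La+x)\to A(a)e^{-ka\cdot x}\qquad(L\to\infty),
\]
where $A$ is real analytic and not identically zero.
\end{lemma}

\begin{proof}
Since $\phi=-R_0(-k^2)U\phi$, the bound and the limit hold with
$A(a)=-(4\pi)^{-1}\int e^{ka\cdot x}U\phi\,dx$. Outside a ball, each
spherical harmonic component of $\phi$ is a multiple of the decaying
modified spherical Bessel function of that order. This function is
asymptotic to a nonzero multiple of $e^{-k|x|}/|x|$. If $A\equiv0$, all
components vanish, and $\phi$ has compact support. This contradicts
unique continuation.
\end{proof}

\begin{lemma}[Independence of the amplitudes]\label{chain}
Let $\vr_i\ne0$ satisfy $|\vr_i|\lec e^{-(\ka+c)|x|}$, let the $\om_i>0$
be distinct, and let $0<\ka_0\le\ka$ and $k>0$. Consider finitely many
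words $I$ of length $p$, all with the same sum
$\om_{i_1}+\dots+\om_{i_p}$, and with $\ka_l^2>0$ for $l<p$. Define $T_I$
by \eqref{TI}. Suppose that
\begin{equation}\label{rel}
 \sum_Ic_I\sum_{\pi\in\mathfrak S_p}
 T_I(g_{\pi(1)},\dots,g_{\pi(p)};a,\xi)=0
\end{equation}
for all real $g_1,\dots,g_p\in C_c^\infty$, all $\xi$ with $|\xi|=k$, and
all $a$ in a nonempty open subset of $S^2$. Then every $c_I$ is zero.
\end{lemma}

\begin{proof}
We use induction on $p$. If $p=1$, there is one word $I=(i)$, and
$T_I=(\tilde g_1\tilde\vr_i)(-i\xi-\ka_0a)$. The map
$(\xi,a)\mapsto-i\xi-\ka_0a$ has complex rank three where $\xi$ and $a$
are not parallel. So $\tilde\vr_i$ does not vanish identically on its
image, and $c_I=0$.

Let $p\ge2$, and suppose that some $c_I\ne0$. Among the first letters of
such words, let $i$ be the one with the largest frequency, and put
$\ka_1=(\ka_0^2-\om_i)^{1/2}$. Take $a'\in S^2$ with
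$\ka_0\,a\cdot a'>\ka_1$. Then $|\ka_1a'-\ka_0a|<\ka_0$. In \eqref{rel},
replace $g_1$ by $g_1(\cdot+La')$, divide by
\[
 b_L=(4\pi L)^{-1}e^{(\ka_0a\cdot a'-\ka_1)L},
\]
and let $L\to\infty$, so that $b_L\to\infty$.

The terms with $\pi(1)\ne1$ are bounded before the division, since the
resolvents and the multiplications are uniformly bounded on $L^1$. So
they drop out. For $\pi(1)=1$ and first letter $i$, put $h=g_1*\vr_i$.
Then
\begin{align*}
 b_L^{-1}R_0(-\ka_1^2)\big[h(\cdot+La')e^{-\ka_0a\cdot\,}\big](x)
 &=\int\frac{Le^{\ka_1(L-|La'+x-x'|)}}{|La'+x-x'|}\,
 h(x')e^{-\ka_0a\cdot x'}\,dx'\\
 &\to\tilde h(\ka_1a'-\ka_0a)\,e^{-\ka_1a'\cdot x}.
\end{align*}
Since $|La'+x-x'|\ge L+a'\cdot(x-x')$, the left side is bounded by
$C\LR{x}e^{\ka_1|x|}$. This growth is absorbed by the next factor
$g_{\pi(2)}*\vr_{i_2}$, so we may pass to the limit in $T_I$. For a first
letter of smaller frequency, the first resolvent decays faster, and the
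same bound shows that the limit is zero. We obtain
\[
 (\tilde g_1\tilde\vr_i)(\ka_1a'-\ka_0a)
 \sum_{I=(i,I')}c_I\sum_{\pi(1)=1}
 T_{I'}(g_{\pi(2)},\dots,g_{\pi(p)};a',\xi)=0,
\]
where $T_{I'}$ is defined with $\ka_1$ in place of $\ka_0$.

As $(a,a')$ varies, $\ka_1a'-\ka_0a$ covers an open subset of $\R^3$. So
for suitable $a$ and $g_1$, the first factor is nonzero for all $a'$ in
an open set. The induction hypothesis now gives $c_I=0$ for every word
beginning with $i$. This contradicts the choice of $i$.
\end{proof}


\end{document}
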